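\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vis}{Vis}

\begin{document}
\title{Visible parts of self-similar sets and of attractors of graph directed IFSs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if a self-similar set $K\subseteq\R^2$ satisfies the open set condition, then its visible part has Hausdorff dimension $\min\{\dim_HK,1\}$ in almost every direction. Nothing is assumed about the rotations or the projections of $K$. Thus the visibility conjecture, recently disproved for general compact sets, is true for these sets. We prove the conjecture more generally for graph directed attractors in $\R^d$ with asymptotically weak separation and a virtually abelian transformation group, and we bound the dimension of the set of exceptional directions.
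\end{abstract}

\section{Introduction}

Our aim is to prove the visibility conjecture for planar self-similar sets with the open set condition, and for a larger class of attractors in $\R^d$. The \textit{visible part} of a compact set $K\subseteq\R^d$ in the direction $\theta\in\Sph$ is
\[
\Vis_\theta K=\{x\in K: x+\xi\theta\notin K\text{ for every }\xi>0\}.
\]
The conjecture (see \cite{JJMO} and \cite[Problem 11]{Mat04}) asserts that
\begin{equation}\label{eq:conj}
\dim_H\Vis_\theta K=\min\{\dim_HK,d-1\}\quad\text{for almost every }\theta\in\Sph .
\end{equation}
Orponen \cite{Orp26} disproved it by constructing a planar compact set with $3/2$-dimensional visible parts. Orponen and Rutar showed that $3/2$ is the sharp almost sure upper bound in the plane (see the account in \cite{HJL}), and He, Jian and Liang \cite{HJL} deduced the bound $d-1/2$ in $\R^d$.

For self-similar sets of dimension greater than $d-1$, the known cases of \eqref{eq:conj} are special examples \cite{JJMO} and sets whose projections are known to be very regular. Falconer and Fraser \cite{FF} treated planar sets with the convex open set condition all of whose projections are intervals. J\"arvenp\"a\"a, J\"arvenp\"a\"a, Suomala and Wu \cite{JJSW} treated sets with the weak separation condition and a finite rotation group whose projections have small boundary, for instance planar sets whose projections are countable unions of intervals. Rossi \cite{Rossi} proved a result of similar type for self-affine sets. Without a hypothesis on projections, the best bounds we know of are those for general compact sets and for Ahlfors $s$-regular sets. For the latter D\k{a}browski \cite{Dab} obtained the bound $s-(1-\sqrt6/3)(s-d+1)$, and Li and Taylor \cite{LT} gave an improved estimate in the plane.

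One ingredient of the proof is a theorem of Farkas \cite{Farkas}, which builds on work of Peres and Shmerkin \cite{PS}, that an attractor contains a separated self-similar subset of almost the same dimension. This usually produces lower bounds. Here it supplies a Frostman measure that we use for an upper bound, because a subset of $K$ is an obstacle to visibility. Suppose that the visible parts are too large. By passing to cylinder sets we reach a situation in which the position of a visible point is nearly independent of the direction it is seen from. We then place a small copy of the self-similar subset at each likely position. This single obstacle serves for all directions at once, and an $L^2$ estimate shows that it blocks a ray that was supposed to be free. As in \cite[Proposition 6]{PS} and \cite[Theorem 1.5]{Farkas}, rotations are handled by observing that commuting orthogonal parts have few distinct products.

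Section \ref{sec:def} fixes notation and Section \ref{sec:main} states the main results. Some consequences are drawn in Sections \ref{sec:app} and \ref{sec:sft}. The main results are proved in Section \ref{sec:proof}.

\subsection{Definitions and Notations}\label{sec:def}

Throughout, $d\ge2$. Consider a finite directed graph with vertex set $\mathcal V=\{1,\dots,q\}$ and edge set $\mathcal E$, in which some edge leaves each vertex. A \textit{graph directed iterated function system} (GD-IFS) assigns to each edge $e$ a similarity $S_e(x)=r_eT_e(x)+v_e$ of $\R^d$, with $0<r_e<1$ and $T_e$ orthogonal. Its \textit{attractor} $(K_1,\dots,K_q)$ consists of the nonempty compact sets determined by
\[
K_i=\bigcup_{j\in\mathcal V}\ \bigcup_{e\text{ from }i\text{ to }j}S_e(K_j).
\]
When $q=1$ we speak of a \textit{self-similar iterated function system} (SS-IFS) and a \textit{self-similar set} $K$. The \textit{strong separation condition} (SSC) then means that the sets $S_e(K)$ are disjoint.

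For a path $\be=(e_1,\dots,e_k)$ ending at $j$ put $S_\be=S_{e_1}\circ\dots\circ S_{e_k}$ and $K_\be=S_\be(K_j)$. Let $r_\be$ and $T_\be$ be the ratio and the orthogonal part of $S_\be$. The empty path corresponds to the identity, and $*$ denotes concatenation. We write $r_{\min}$ and $r_{\max}$ for the least and greatest of the $r_e$. The system is \textit{strongly connected} if every vertex can be reached from every other. In that case all the $K_j$ have the same Hausdorff dimension.

The \textit{transformation group} $\mathcal T_j$ is generated by the $T_\be$ with $\be$ a cycle at $j$. A group is \textit{virtually abelian} if it has an abelian subgroup of finite index. Finite groups, abelian groups and all groups of orthogonal transformations of $\R^2$ have this property.

Let $B(x,r)$ denote the open ball. For $0<r\le1$ put
\[
\mathcal N(r)=\sup_{x\in\R^d}\#\{S_\be:\ r/2<r_\be\le r,\ K_\be\cap B(x,r)\ne\emptyset\},
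\]
where equal maps are counted once. The \textit{asymptotically weak separation condition} (AWSC), introduced by Feng \cite{Feng}, requires that $\mathcal N(r)=O(r^{-\eps})$ for every $\eps>0$. The function $\mathcal N$ is bounded under the open set condition. It is also bounded for an SS-IFS with the weak separation condition whose attractor is not contained in a hyperplane \cite[Theorem 1]{Zerner}.

We write $|m|$ for the total mass of a measure $m$. In any Euclidean space, $\D_k$ is the partition into half-open dyadic cubes of side $2^{-k}$, and $\D_k(x)$ is the cube containing $x$. Logarithms are to base $2$. The entropy and mutual information of finite-valued random variables are denoted by $H(\cdot)$ and $I(\cdot\,;\cdot)$.

\subsection{The visibility theorems}\label{sec:main}

The main result bounds the set of directions in which the visible part is large.

\begin{thm}\label{thm:main}
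Let $(K_1,\dots,K_q)$ be the attractor of a strongly connected GD-IFS in $\R^d$ that satisfies the AWSC. Let $j\in\mathcal V$ and assume that $\mathcal T_j$ is virtually abelian. Then for every $t\in(d-1,d]$
\[
\dim_H\{\theta\in\Sph:\dim_H\Vis_\theta K_j>t\}\le2(d-1)-t .
\]
\end{thm}

The right-hand side is less than $d-1$, and this gives the conjecture.

\begin{thm}\label{thm:ae}
Under the assumptions of Theorem \ref{thm:main}, for almost every $\theta\in\Sph$
\[
\dim_H\Vis_\theta K_j=\min\{\dim_HK_j,d-1\}.
\]
\end{thm}

Indeed, letting $t$ decrease to $d-1$ along a sequence gives the upper bound $d-1$, and the bound $\dim_HK_j$ is trivial. The sets $K_j$ and $\Vis_\theta K_j$ have the same projection onto $\theta^\perp$, so the lower bound is the Marstrand--Mattila projection theorem \cite[Chapter 9]{Mat95}.

In the plane the assumption on the group is automatic.

\begin{cor}\label{cor:plane}
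Let $K\subseteq\R^2$ be a self-similar set that satisfies the open set condition, or more generally the AWSC. Then $\dim_H\Vis_\theta K=\min\{\dim_HK,1\}$ for almost every $\theta$. For $1<t\le2$, the directions with $\dim_H\Vis_\theta K>t$ form a set of Hausdorff dimension at most $2-t$.
\end{cor}

\begin{rem}
We do not settle \eqref{eq:conj} for systems that fail the AWSC, or for groups that are not virtually abelian when $d\ge3$. Also, under their hypotheses on projections, \cite{FF} and \cite{JJSW} control the box or Assouad dimension in prescribed directions. Our results concern Hausdorff dimension and typical directions.
\end{rem}

\subsection{Application of the visibility theorems}\label{sec:app}

A basic example is the four corner Cantor set with ratio $\lambda\in(1/4,1/2)$. For $\lambda\ge1/3$ its projections, apart from those onto the axes, are finite unions of intervals, and \cite{JJSW} applies. Corollary \ref{cor:plane} shows that almost all visible parts are one-dimensional in the whole range of $\lambda$.

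Our first general application allows the observer to stand in any gap of the set. Call $x\in K$ \textit{locally visible} in direction $\theta$ if $x+\xi\theta\notin K$ for all sufficiently small $\xi>0$.

\begin{cor}
Under the assumptions of Theorem \ref{thm:main}, for almost every $\theta$ the points of $K_j$ that are locally visible in direction $\theta$ form a set of Hausdorff dimension at most $d-1$.
\end{cor}

\begin{proof}
A locally visible point is visible in each sufficiently small set $K_\be\subseteq K_j$ that contains it. If $\be$ ends at $i$ then
\begin{equation}\label{eq:equiv}
\Vis_\theta K_\be=S_\be\bigl(\Vis_{T_\be^{-1}\theta}K_i\bigr).
\end{equation}
The group $\mathcal T_i$ is conjugate to $\mathcal T_j$, so Theorem \ref{thm:ae} applies to $K_i$. There are only countably many paths.
\end{proof}

A similar argument removes strong connectedness.

\begin{cor}\label{cor:reducible}
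If a GD-IFS in $\R^d$ satisfies the AWSC and all its transformation groups are virtually abelian, then \eqref{eq:conj} holds for every $K_j$.
\end{cor}

\begin{proof}
Every infinite path eventually stays in one strongly connected component of the graph. Hence $K_j$ is a countable union of similar copies of attractors of such components, and these subsystems inherit both assumptions. A visible point of $K_j$ is visible in every copy that contains it. Theorem \ref{thm:ae} gives the upper bound, and the lower bound holds for all compact sets.
\end{proof}

\subsection{Visibility for subshifts of finite type}\label{sec:sft}

Let $\{S_i\}_{i=1}^q$ be an SS-IFS in $\R^d$ and let $A$ be a $q\times q$ matrix of zeros and ones. Let $F_A$ be the set of points $\lim_kS_{i_1}\circ\dots\circ S_{i_k}(0)$, taken over the sequences with $A_{i_k,i_{k+1}}=1$ for all $k$. Assume that $F_A\neq\emptyset$.

\begin{thm}
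If $\{S_i\}_{i=1}^q$ satisfies the AWSC and has a virtually abelian transformation group, then \eqref{eq:conj} holds for $F_A$.
\end{thm}

\begin{proof}
Delete the symbols that begin no admissible infinite sequence. Whenever $A_{i,j}=1$, join $i$ to $j$ by an edge carrying the map $S_i$. The resulting GD-IFS satisfies the assumptions of Corollary \ref{cor:reducible}, and $F_A=\bigcup_iK_i$. Hence $\Vis_\theta F_A\subseteq\bigcup_i\Vis_\theta K_i$, which gives the upper bound.
\end{proof}

In particular, \eqref{eq:conj} holds in every dimension for subsets of the unit cube defined by forbidding certain digits, or certain pairs of consecutive digits, in an integer base.

\section{Proof of the visibility theorems}\label{sec:proof}

It remains to prove Theorem \ref{thm:main}. We fix a GD-IFS as in that theorem and write
\[
n=d-1,\qquad s=\dim_HK_j .
\]
We may assume that $s>n$, since otherwise the set of directions is empty. After conjugating by a homothety we may assume that every $K_i$ lies in $B(0,1/2)$, so that $\operatorname{diam}K_\be<r_\be$. The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on the system and on fixed exponents, but not on the scale parameters.

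We use the following part of \cite[Theorem 1.1]{Farkas}: \textit{if a strongly connected GD-IFS has attractor $(K_1,\dots,K_q)$ and $K_i$ is not a singleton, then for every $\eps>0$ the set $K_i$ contains a self-similar set with the SSC and with dimension greater than $\dim_HK_i-\eps$.} The packing argument in part (b) below is that of \cite[Theorem 3.2]{Fal} and \cite[Lemma 2.6]{Farkas}.

\begin{lem}\label{lem:approx}
Let $K$ be one of the sets $K_i$. For every $\eps>0$ there is $C$ such that the following hold for all $x\in K$ and $0<r\le1$.
\begin{enumerate}
\item[(a)] There is a probability measure $\lambda$ on $K\cap B(x,r)$ with $\lambda(B(x',\rho))\le C(\rho/r)^{s-\eps}$ for all $x'\in\R^d$ and $0<\rho\le r$.
\item[(b)] For $0<\rho\le r$, the set $K\cap B(x,r)$ can be covered by $C\rho^{-\eps}(r/\rho)^s$ balls of radius $\rho$.
\end{enumerate}
\end{lem}

\begin{proof}
There is a path $\be$ from $i$ with $x\in K_\be$ and $r_{\min}r\le r_\be\le r$. Extending it back to $i$ by a path of bounded length, we get a cycle $\bff$ with
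\begin{equation}\label{eq:copy}
S_\bff(K)\subseteq K\cap B(x,r),\qquad cr\le r_\bff\le r .
\end{equation}
Take a self-similar subset of $K$ with the SSC and dimension $s'>s-\eps$. Its natural probability measure gives mass at most $C\rho^{s'}$ to balls of radius $\rho$. The image of this measure under $S_\bff$ satisfies (a).

Given $M$ disjoint balls of radius $\rho\le1$ centred in $K$, the maps from \eqref{eq:copy} form an SS-IFS with the SSC whose attractor lies in $K$. Its similarity dimension is at most $s$, so $M(c\rho)^s\le1$. Hence each of $K_1,\dots,K_q$ is covered by $C\rho^{-s}$ balls of radius $\rho$. By the AWSC, $K\cap B(x,r)$ is covered by $Cr^{-\eps}$ sets $K_\be$ with $r_{\min}r\le r_\be\le r$. Each of these is covered by $C(r/\rho)^s$ balls of radius $\rho$, which proves (b).
\end{proof}

\begin{lem}\label{lem:rot}
The paths of length at most $N$ have at most $CN^C$ distinct orthogonal parts.
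\end{lem}

\begin{proof}
For each vertex $i$ fix a path $\mathbf a_i$ from $j$ to $i$ and a path $\mathbf b_i$ from $i$ to $j$. For an edge $e$ from $i$ to $i'$ put
\[
\widetilde T_e=T_{\mathbf a_i}T_eT_{\mathbf a_{i'}}^{-1}=T_{\mathbf a_i*e*\mathbf b_{i'}}T_{\mathbf a_{i'}*\mathbf b_{i'}}^{-1}\in\mathcal T_j .
\]
These finitely many elements generate a virtually abelian group, which has polynomial growth. If $\be=(e_1,\dots,e_k)$ goes from $i$ to $i'$, then $T_\be=T_{\mathbf a_i}^{-1}\widetilde T_{e_1}\cdots\widetilde T_{e_k}T_{\mathbf a_{i'}}$.
\end{proof}

We next introduce coordinates for lines. Write points as $x=(y,z)\in\R^n\times\R$, and identify $(b,v)\in\R^{2n}$ with the line $\{(b+zv,z):z\in\R\}$. Put
\[
\Omega=[-1,1]^d\times[-1,1]^n,\qquad L(x,v)=(y-zv,v).
\]
Thus $L(x,v)$ is the line through $x$ with direction $(v,1)$. A \textit{tube} of level $l\ge0$ is a cube $U\in\D_l$ in $\R^{2n}$ that meets $L(\Omega)$. Its projection to the $v$-coordinate is a cube $A(U)\in\D_l$ in $\R^n$. A cube $Q\in\D_l$ in $\R^d$ is \textit{incident} to $U$ if there is $(x,v)\in\Omega$ with $x\in Q$ and $L(x,v)\in U$.

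Suppose that $Q$ is incident to $U$, that $(b,v)\in U\cap L(\Omega)$, and that $(y,z)$ is within distance $2^{-l}$ of $Q$. Then
\begin{equation}\label{eq:near}
2^l(y-zv-b)\in[-6,6]^n .
\end{equation}
To see this, take $(y',z',v')\in\Omega$ with $(y',z')\in Q$ and $(b',v')=L(y',z',v')\in U$, and write
\[
y-zv-b=(y-y')-(z-z')v+z'(v'-v)+(b'-b).
\]

Fix a smooth compactly supported $\varphi\ge0$ on $\R^n$ with $\varphi\ge1$ on $[-6,6]^n$. For a finite measure $\omega$ on $[-1,1]^d$ define
\[
F_l\omega(b,v)=\int2^{nl}\varphi\bigl(2^l(y-zv-b)\bigr)\,d\omega(y,z).
\]
Let $\omega^h$ be the restriction of $\omega$ to $\{z\ge h\}$. For a tube $U$ of level $l$ put
\[
g_\omega(U)=\sup_{h\in2^{-l}\mathbb Z}\ \sup_U\,\bigl|F_{l+1}\omega^h-F_l\omega^h\bigr| .
\]

The next lemma is a maximal version of the classical Sobolev estimate for projections. That estimate was brought to the visibility problem by Orponen \cite{Orp23}; see also \cite{Dab}.

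\begin{lem}\label{lem:L2}
For every $\omega$ and $l\ge0$, summing over the tubes of level $l$,
\[
\sum_Ug_\omega(U)^2\le C(l+1)^2\,2^{3nl}\sum_{Q\in\D_l}\omega(Q)^2 ,
\]
where $C$ depends only on $d$ and $\varphi$.
\end{lem}

\begin{proof}
Let $\chi$ be a real, smooth, compactly supported function on $\R^n$ with $\int\chi=0$. Let $f$ be a real Borel function with $|f|\le1$ on $[-1,1]^d$, and put
\[
G(b,v)=\int2^{nl}\chi\bigl(2^l(y-zv-b)\bigr)f(y,z)\,d\omega(y,z).
\]
Fix a smooth compactly supported $\zeta\ge0$ with $\zeta=1$ on $[-2,2]^n$. Expanding the square gives
\[
\iint G(b,v)^2\zeta(v)\,db\,dv\le\iint|\Phi(x-x')|\,d\omega(x)\,d\omega(x'),
\]
where
\[
\Phi(y,z)=2^{nl}\int\Psi\bigl(2^l(y-zv)\bigr)\zeta(v)\,dv,\qquad\Psi(w)=\int\chi(w+b)\chi(b)\,db .
\]
Clearly $|\Phi|\le C2^{nl}$, and $\Phi(y,z)=0$ unless $|y|\le C(|z|+2^{-l})$. For $|z|\ge2^{-l}$ a change of variables gives
\[
\Phi(y,z)=|z|^{-n}\int\Psi(w)\,\zeta\Bigl(\frac yz-\frac w{2^lz}\Bigr)\,dw .
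\]
The function $\Psi$ is even and has integral zero, so by Taylor's theorem this integral is $O((2^l|z|)^{-2})$. Altogether $|\Phi(x)|\le C2^{nl}(1+2^l|x|)^{-d-1}$. Split the double integral over pairs $Q,Q'\in\D_l$ and use $2\omega(Q)\omega(Q')\le\omega(Q)^2+\omega(Q')^2$. As $(1+|x|)^{-d-1}$ is summable over $\mathbb Z^d$, we obtain
\begin{equation}\label{eq:G}
\iint G(b,v)^2\zeta(v)\,db\,dv\le C2^{nl}\sum_{Q\in\D_l}\omega(Q)^2 .
\end{equation}

Let $F=F_{l+1}\omega-F_l\omega$. For each multi-index $\beta$, the function $2^{-l|\beta|}\partial^\beta F$ has the form $G$. Here $\chi$ is $2^n\varphi(2\,\cdot)-\varphi$ or one of its derivatives, and $f$ is plus or minus a power of $z$. The Sobolev inequality on a cube in $\R^{2n}$ gives
\[
\sup_U|F|^2\le C2^{2nl}\sum_{|\beta|\le n+1}\int_U\bigl|2^{-l|\beta|}\partial^\beta F\bigr|^2 .
\]
Summing over $U$ and using \eqref{eq:G},
\begin{equation}\label{eq:nomax}
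\sum_U\sup_U|F_{l+1}\omega-F_l\omega|^2\le C2^{3nl}\sum_{Q\in\D_l}\omega(Q)^2 .
\end{equation}

Finally, let $\omega_J$ be the restriction of $\omega$ to $\{z\in J\}$. For $h\in2^{-l}\mathbb Z$, the set $[h,\infty)\cap[-2,2)$ is a disjoint union of at most $4(l+1)$ intervals from $\D_0\cup\dots\cup\D_l$. By the Cauchy--Schwarz inequality,
\[
g_\omega(U)^2\le4(l+1)\sum_{i=0}^l\sum_{J\in\D_i}\sup_U|F_{l+1}\omega_J-F_l\omega_J|^2 .
\]
Apply \eqref{eq:nomax} to each $\omega_J$. For each $i\le l$ we have $\sum_{J\in\D_i}\sum_{Q\in\D_l}\omega_J(Q)^2=\sum_{Q\in\D_l}\omega(Q)^2$, and the lemma follows.
\end{proof}

We now show that a measure of dimension greater than $2n$ on $\Omega$ cannot use few points and few lines at the same time. Comparing incidences at successive scales is the high-low method of Guth, Solomon and Wang \cite{GSW}. Its use for sets of point-line pairs follows Cohen, Pohoata and Zakharov \cite{CPZ}.

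\begin{lem}\label{lem:inc}
Let $\tau,\eta>0$, $\Lambda\ge1$ and $l\ge1$. Let $m$ be a measure on $\Omega$ with $|m|\le1$ and
\[
m(D)\le\Lambda2^{-(2n+\tau)i}\qquad(D\in\D_i,\ 0\le i\le l).
\]
Let $\cP\subseteq\D_l$ be a finite family of cubes in $\R^d$ and $\cU$ a family of tubes of level $l$. Then
\[
m\Bigl\{(x,v):x\in\bigcup\cP,\ L(x,v)\in\bigcup\cU\Bigr\}^3\le C\Lambda^2\,2^{(\eta-3n-\tau)l}\,\#\cP\,\#\cU ,
\]
where $C$ depends only on $d$ and $\eta$.
\end{lem}

\begin{proof}
We may replace $m$ by its restriction to the set on the left, and assume that $|m|>0$. Fix an integer $R>3n/\eta$ and put $l_p=\lfloor pl/R\rfloor$ for $0\le p\le R$.

We first make the $x$-marginal uniform at these levels. Take $p=R,R-1,\dots,0$ in turn. Among the cubes of $\D_{l_p}$ that meet $[-1,1]^d$, discard those whose current marginal mass is less than half the average. The remaining masses lie in at most $Cl$ dyadic ranges, and we keep the range that carries most mass. Such a step does not change the masses of the surviving cubes of finer levels. We end with a restriction $m'$ of $m$ and numbers $\alpha_p>0$ such that $|m'|\ge(Cl)^{-R-1}|m|$ and the $x$-marginal $\mu$ of $m'$ satisfies
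\[
\mu(Q)\in\{0\}\cup[\alpha_p,2\alpha_p]\qquad(Q\in\D_{l_p},\ 0\le p\le R).
\]
Let $\nu$ be the image of $m'$ under $L$, and put
\[
\beta_p=\sum_{U\in\D_{l_p}}\nu(U)^2,\qquad E_p=2^{3nl_p}\alpha_p\beta_p,\qquad E=\max\{1,E_0,\dots,E_R\}.
\]

For $Q$ and $U$ of level $l_p$, the set $\{x\in Q,\ L(x,v)\in U\}$ lies in the dyadic cube $Q\times A(U)$. Hence $U$ is incident to at least $\Lambda^{-1}2^{(2n+\tau)l_p}\nu(U)$ cubes of positive $\mu$-measure. By \eqref{eq:near}, each of them contributes at least $2^{nl_p}\alpha_p$ to $F_{l_p}\mu$ on $U\cap L(\Omega)$. Thus
\[
\int F_{l_p}\mu\,d\nu\ge\Lambda^{-1}2^{\tau l_p}E_p .
\]

For an upper bound, suppose that $l_{p'}\le i<l_{p'+1}$. Then $\sum_{Q\in\D_i}\mu(Q)^2\le2\alpha_{p'}$ and $\sum_{U\in\D_i}\nu(U)^2\le\beta_{p'}$. Lemma \ref{lem:L2} and the Cauchy--Schwarz inequality give
\[
\int|F_{i+1}\mu-F_i\mu|\,d\nu\le\sum_{U\in\D_i}g_\mu(U)\nu(U)\le Cl\,2^{3nl/(2R)}E^{1/2}.
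\]
Sum over $i<l_p$ and use $F_0\mu\le C$. With $B=Cl^22^{3nl/(2R)}\ge1$ we find
\[
2^{\tau l_p}E_p\le\Lambda BE^{1/2}\qquad(0\le p\le R).
\]
It follows first that $E^{1/2}\le\Lambda B$, and then that $E_R\le\Lambda^2B^22^{-\tau l}$. On the other hand $\alpha_R\ge|m'|/(2\#\cP)$ and $\beta_R\ge|m'|^2/\#\cU$. Therefore
\[
|m'|^3\le2\Lambda^2B^22^{-(3n+\tau)l}\,\#\cP\,\#\cU .
\]
Since $(Cl)^{3R+3}B^2=O(2^{\eta l})$, the lemma follows.
\end{proof}

The next proposition constructs the obstacle. Condition (iii) says that position and direction are nearly independent at the single scale $2^{-k}$. A related stability property of directions is used for the initial incidence estimate in \cite{CPZ}.

\begin{prop}\label{prop:block}
Let $K\subseteq[-1,1]^d$ be a compact set that satisfies the conclusion of Lemma \ref{lem:approx}. Let $0<\tau\le1$ and $\eps=\tau/25$. If $k$ is large enough in terms of $K$ and $\tau$, then there is no measure $m$ carried by
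\[
W=\{(x,v)\in\Omega:\ x\in K,\ x+\xi(v,1)\notin K\text{ for every }\xi>0\}
\]
with all of the following properties:
\begin{enumerate}
\item[(i)] $2^{-\eps k}\le|m|\le1$;
\item[(ii)] $m(D)\le2^{\eps k}2^{-(2n+\tau)l}$ for all $l\ge0$ and $D\in\D_l$;
\item[(iii)] $m(Q\times A)\le2^{\eps k}p_Qw_A$ for all $Q\in\D_k$ in $\R^d$ and $A\in\D_k$ in $\R^n$, where $p_Q,w_A\ge0$, $\sum_Qp_Q\le1$ and $\sum_Aw_A\le1$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $m$ exists and $k$ is large. By (iii), the cubes $Q$ with $p_Q<2^{-(d+1)k}$ account for mass at most $C2^{(\eps-1)k}\le|m|/2$. The other values $p_Q$ lie in at most $Ck$ dyadic ranges. Choose the range that carries most mass, let $\cP$ be its cubes of positive mass, and restrict $m$ to $\{x\in\bigcup\cP\}$. Then (ii) still holds, and
\begin{equation}\label{eq:unif}
|m|\ge2^{-2\eps k},\qquad m(Q\times A)\le\frac{2\cdot2^{\eps k}w_A}{\#\cP}.
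\end{equation}
By (ii), each $Q\in\cP$ accounts for mass at most $C2^{(\eps-n-\tau)k}$. Hence
\begin{equation}\label{eq:Pbig}
\#\cP\ge c2^{(n+\tau-3\eps)k}.
\end{equation}

For $Q\in\cP$ pick $x_Q\in K\cap Q$. Let $\lambda_Q$ be the measure on $K\cap B(x_Q,2^{-k})$ given by Lemma \ref{lem:approx}(a), and put
\[
\omega=\frac1{\#\cP}\sum_{Q\in\cP}\lambda_Q .
\]
For $x=(y,z)$ let $h(x)$ be the least element of $2^{-k}\mathbb Z$ that is strictly greater than $z$. We estimate $F_k\omega^{h(x)}(L(x,v))$ in two ways.

\medskip
\noindent\textit{Lower bound.} For a tube $U$ of level $k$, call an interval $J\in\D_k$ \textit{occupied} if the set $\{z\in J,\ L(x,v)\in U\}$ has positive $m$-measure. By \eqref{eq:near}, at most $C$ cubes in $\R^n\times J$ are incident to $U$. So by \eqref{eq:unif} this set has measure at most $C2^{\eps k}w_{A(U)}/\#\cP$.

For every $U$, remove these sets for the $M$ highest occupied intervals, or for all of them if there are fewer than $M$. Each cube $A$ equals $A(U)$ for at most $C2^{nk}$ tubes. The total mass removed is therefore at most $C_1M2^{(n+\eps)k}/\#\cP$, for some constant $C_1$. Choose
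\[
M=\bigl\lfloor(4C_1)^{-1}|m|\,2^{-(n+\eps)k}\,\#\cP\bigr\rfloor .
\]
Then the mass removed is at most $|m|/4$. By \eqref{eq:unif} and \eqref{eq:Pbig}, $M\ge c2^{(\tau-6\eps)k}\ge2$.

For almost every remaining $(x,v)$, the tube $U$ containing $L(x,v)$ has at least $M$ occupied intervals above $\D_k(z)$. At least $M-1$ of them lie in $[h(x)+2^{-k},\infty)$. Each of these supplies a different cube $Q\in\cP$ which is incident to $U$ and for which $\lambda_Q$ is carried by $\R^n\times[h(x),\infty)$. By \eqref{eq:near},
\begin{equation}\label{eq:lower}
F_k\omega^{h(x)}(L(x,v))\ge\frac{2^{nk}(M-1)}{\#\cP}\ge c2^{-3\eps k}
\end{equation}
on a set of measure at least $3|m|/4$.

\medskip
\noindent\textit{Upper bound.} For $l\ge k$ let $\cP_l$ be the family of cubes of $\D_l$ that meet $K\cap\bigcup\cP$. Lemma \ref{lem:approx}(b) gives
\[
\#\cP_l\le C2^{\eps l}2^{s(l-k)}\,\#\cP .
\]
A cube of $\D_l$ meets at most $C$ of the balls $B(x_Q,2^{-k})$. By Lemma \ref{lem:approx}(a), its $\omega$-measure is at most $C2^{-(s-\eps)(l-k)}/\#\cP$. As $|\omega|=1$,
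\[
\#\cP_l\sum_{Q\in\D_l}\omega(Q)^2\le C2^{2\eps l}.
\]
Let $\cU_l$ be the family of tubes of level $l$ with $g_\omega(U)>2^{-4\eps l}$. By Lemma \ref{lem:L2},
\[
\#\cP_l\,\#\cU_l\le C(l+1)^22^{(3n+10\eps)l}\le C2^{(3n+11\eps)l}.
\]
The measure $m$ is carried by $\{x\in\bigcup\cP_l\}$. Lemma \ref{lem:inc}, with $\eta=\eps$ and $\Lambda=2^{\eps k}\le2^{\eps l}$, yields
\[
m\Bigl\{L(x,v)\in\bigcup\cU_l\Bigr\}\le C2^{(14\eps-\tau)l/3}\le C2^{-3\eps l}.
\]
The sum of these bounds over $l\ge k$ is at most $C2^{-3\eps k}\le|m|/4$.

Hence some $(x,v)\in W$ satisfies \eqref{eq:lower} while its line $\ell=L(x,v)$ lies in no tube of $\bigcup_{l\ge k}\cU_l$. Put $h=h(x)$. Since $(x,v)\in W$, the line $\ell$ misses the compact set $K\cap(\R^n\times[h,\infty))$. So $F_l\omega^h(\ell)=0$ for all large $l$. As $h\in2^{-l}\mathbb Z$ for every $l\ge k$, telescoping gives
\[
F_k\omega^h(\ell)\le\sum_{l\ge k}g_\omega(\D_l(\ell))\le\sum_{l\ge k}2^{-4\eps l}\le C2^{-4\eps k}.
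\]
For large $k$ this contradicts \eqref{eq:lower}.
\end{proof}

We shall produce such a measure by magnifying cylinder sets. Condition (iii) will come from the following lemma, in which the joint distribution is arbitrary.

\begin{lem}\label{lem:info}
Let $e_1,e_2,\dots$ be random elements of $\mathcal E$, let $\theta$ be a random element of $\Sph$, and put $\Theta_M=\D_M(\theta)$. For every $\gamma>0$ there is $c_\gamma>0$ such that, for all large $N$, some integer $M\in[c_\gamma N,N]$ satisfies
\[
\frac1N\sum_{a=0}^{N-1}I(e_{a+1},\dots,e_{a+M};\Theta_M)\le\gamma M .
\]
\end{lem}

\begin{proof}
Let $h(p,M)$ be the conditional entropy of $e_p$ given $\Theta_M$ and the letters $e_{p'}$ with $\max\{1,p-M\}\le p'<p$. It is nonincreasing in $M$. Hence so is
\[
\bar h(M)=\frac1N\sum_{p=1}^{2N}h(p,M)\in[0,2\log\#\mathcal E].
\]
Fix an integer $R\ge2$. Among the numbers $\lfloor NR^{-i}\rfloor$, $0\le i\le R$, there are two consecutive ones, $M$ and $M'\le M/R$, with $\bar h(M')-\bar h(M)\le2R^{-1}\log\#\mathcal E$.

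Since $\Theta_M$ determines $\Theta_{M'}$, the chain rule bounds $I(e_{a+1},\dots,e_{a+M};\Theta_M)$ by
\[
H(\Theta_{M'})+\sum_{p=a+1}^{a+M}\bigl[H(e_p\mid e_{a+1},\dots,e_{p-1},\Theta_{M'})-H(e_p\mid e_{a+1},\dots,e_{p-1},\Theta_M)\bigr].
\]
Each of the first $M'$ brackets is at most $\log\#\mathcal E$. In each later bracket, the letters $e_{a+1},\dots,e_{p-1}$ include the $M'$ letters preceding $e_p$, and there are fewer than $M$ of them. Such a bracket is therefore at most $h(p,M')-h(p,M)$, which is nonnegative. Each $p\le2N$ occurs for at most $M$ values of $a$, and $H(\Theta_{M'})\le C(M'+1)$. So for large $N$ the average over $a$ is at most
\[
C(M'+1)+M\bigl(\bar h(M')-\bar h(M)\bigr)\le CM/R ,
\]
with $C$ independent of $R$. Take $R\ge C/\gamma$ and $c_\gamma=R^{-R}/2$.
\end{proof}

For the next lemma fix $u>0$ and $0<t'<t$. Let $\sigma$ be a probability measure on $\Sph$, and let $(\mu_\theta)$ be a Borel family of probability measures on $K_j$. Assume that for all balls and $\sigma$-almost every $\theta$
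\begin{equation}\label{eq:frost}
\sigma(B(\theta',\rho))\le C\rho^u,\qquad\mu_\theta(B(x',\rho))\le C\rho^t .
\end{equation}
Choose $\theta$ according to $\sigma$, and then $x$ according to $\mu_\theta$. We write $\PP$ and $\EE$ for the resulting probability and expectation.

Order the edges. Starting with the empty path $\be_0$ at $j$, let $e_{a+1}$ be the first edge that extends $\be_a$ to a path $\be_{a+1}$ with $x\in K_{\be_{a+1}}$. These edges are Borel functions of $x$. Put
\[
\rho_a=r_{\be_a},\qquad x_a=S_{\be_a}^{-1}(x),\qquad\theta_a=T_{\be_a}^{-1}(\theta).
\]

The selection of scales in the following proof is a form of Pliss's lemma \cite{Pliss}.

\begin{lem}\label{lem:zoom}
There are $c_0>0$ and numbers $\Gamma_N=2^{o(N)}$ with the following property. If $N$ is large, then for at least $2c_0N$ of the integers $0\le a<N$ there is an event $G_a$ with $\PP(G_a)\ge c_0$ such that
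\[
\PP\bigl(G_a\cap\{x_a\in B,\ \theta_a\in B'\}\bigr)\le\Gamma_N\rho^{t'+u}
\]
for all $\rho>0$ and all Borel sets $B,B'$ of diameter less than $\rho$.
\end{lem}

\begin{proof}
Put $f(l)=-\log\mu_\theta(B(x,2^{-l}))$ and $\Delta_l=f(l+1)-f(l)\ge0$. These are almost surely finite, with $f(0)=0$ and $f(l)\ge tl-C$. Every probability measure $\mu$ on $\R^d$ satisfies
\[
\int\frac{\mu(B(x,2\rho))}{\mu(B(x,\rho))}\,d\mu(x)\le C .
\]
Indeed, divide $\R^d$ into cubes of diameter $\rho/2$. The integral over a cube is at most the measure of its $2\rho$-neighbourhood, and these neighbourhoods have bounded overlap. Thus $\EE\,2^{\Delta_l}\le C$, and so $\EE\,\Delta_l^2\le C$.

Call $l$ \textit{good} if $f(l')-f(l)\ge t'(l'-l)$ for all $l'\ge l$. Put $\psi(l)=\min_{l'\ge l}(f(l')-t'l')$. If $l$ is not good then $\psi(l+1)=\psi(l)$, and if $l$ is good then $\psi(l+1)-\psi(l)\le\Delta_l$. Also $\psi(0)\le0$ and $\psi(N')\ge(t-t')N'-C$. Therefore
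\[
(t-t')N'-C\le\sum_{l<N'}\EE\bigl[\Delta_l\mathbf 1_{\{l\text{ good}\}}\bigr]\le(CN')^{1/2}\Bigl(\sum_{l<N'}\PP(l\text{ good})\Bigr)^{1/2}.
\]
So for large $N'$ the expected number of good $l<N'$ is at least $cN'$.

Let $a(l)$ be the least $a$ with $\rho_a\le2^{-l}$. Then $r_{\min}2^{-l}\le\rho_{a(l)}\le2^{-l}$. Hence $a(l)\le Cl$, and the map $l\mapsto a(l)$ is at most $C$-to-one. If $l$ is good and $a=a(l)$, then
\begin{equation}\label{eq:good}
\mu_\theta(B(x,\rho\rho_a))\le(2\rho)^{t'}\mu_\theta(B(x,\rho_a/r_{\min}))\qquad\text{for all }0<\rho\le1 .
\end{equation}
Let $G_a'$ be the event \eqref{eq:good}. Taking $N'=\lfloor N/C\rfloor$, we find $c_0>0$ such that $\sum_{a<N}\PP(G_a')\ge4c_0N$ for all large $N$.

Next we pass from balls to cylinder sets. Let $Z_a(x)$ be the pair consisting of the map $S_{\be_a}$ and the last vertex of $\be_a$. Let $[x]_a$ be the set of $x'\in K_j$ with $Z_a(x')=Z_a(x)$, and put
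\[
Y_a=\frac{\mu_\theta(B(x,\rho_a/r_{\min}))}{\mu_\theta([x]_a)} .
\]
For fixed $\theta$, the integral of $Y_a$ over one class $[x]_a$ is at most the $\mu_\theta$-measure of the $(\rho_a/r_{\min})$-neighbourhood of $K_{\be_a}$. When $a<N$, the possible ratios lie in $[r_{\min}^N,1]$, hence in at most $CN$ dyadic ranges. By the AWSC, no point belongs to more than $2^{o(N)}$ of these neighbourhoods. So there are numbers $\Gamma_N'=2^{o(N)}$ with $\EE\,Y_a\le c_0\Gamma_N'$ for all $a<N$.

Put $G_a=G_a'\cap\{Y_a\le\Gamma_N'\}$. By Markov's inequality, $\sum_{a<N}\PP(G_a)\ge3c_0N$. Hence $\PP(G_a)\ge c_0$ for at least $2c_0N$ values of $a$.

It suffices to prove the required estimate for $\rho\le1$. Fix $\theta$ and a class $[x]_a$. Suppose that a point $x^*$ of this class satisfies both $G_a$ and $x_a\in B$. Then all such points of the class lie in $B(x^*,\rho\rho_a)$. By \eqref{eq:good} and the bound on $Y_a$ at $x^*$, their $\mu_\theta$-measure is at most $(2\rho)^{t'}\Gamma_N'\mu_\theta([x]_a)$. Summing over the classes,
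\[
\PP\bigl(G_a\cap\{x_a\in B\}\mid\theta\bigr)\le(2\rho)^{t'}\Gamma_N' .
\]
By Lemma \ref{lem:rot}, the condition $\theta_a\in B'$ confines $\theta$ to a fixed union of $CN^C$ orthogonal images of $B'$. This union has $\sigma$-measure at most $CN^C\rho^u$. Multiplying the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose that the set $E=\{\theta:\dim_H\Vis_\theta K_j>t\}$ has dimension greater than $2n-t$. Choose $u$ and $t'$ with
\[
2n-t<u<\dim_HE,\qquad2n-u<t'<t .
\]
Put $\tau=t'+u-2n\in(0,1)$ and $\eps=\tau/25$.

We first find measures as in \eqref{eq:frost}. The set of pairs $(x,\theta)$ with $x\in\Vis_\theta K_j$ is Borel, because its complement in $K_j\times\Sph$ is $\sigma$-compact. For an integer $C$, consider the pairs $(\theta,\mu)$ in which $\mu$ is a probability measure on $K_j$ with $\mu(\Vis_\theta K_j)=1$ and $\mu(B(x,\rho))\le C\rho^t$ for all balls. These pairs form a Borel set \cite[Theorem 17.25]{Kechris}, so its projection $E_C$ to $\Sph$ is analytic. By Frostman's lemma $E\subseteq\bigcup_CE_C$, and hence $\dim_HE_C>u$ for some $C$. Frostman's lemma for analytic sets \cite[Appendix B]{BP} gives a probability measure $\sigma$ on $E_C$ with $\sigma(B(\theta,\rho))=O(\rho^u)$. The Jankov--von Neumann theorem \cite[Theorem 18.1]{Kechris} gives a universally measurable choice $\theta\mapsto\mu_\theta$, which is Borel after a change on a $\sigma$-null set. Thus \eqref{eq:frost} holds, and $x\in\Vis_\theta K_j$ almost surely. By \eqref{eq:equiv}, almost surely
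\begin{equation}\label{eq:stillvis}
x_a\in\Vis_{\theta_a}K_i\quad\text{whenever $\be_a$ ends at }i .
\end{equation}

Let $c_0$ be given by Lemma \ref{lem:zoom}. Fix $\kappa\in(0,1]$ with $r_{\max}\le2^{-\kappa}$, and put
\[
c_1=\frac{c_0}{2dq},\qquad\gamma=\frac{\kappa c_0c_1\eps}6 .
\]
Let $N$ be large, take $M\in[c_\gamma N,N]$ from Lemma \ref{lem:info}, and put $k=\lfloor\kappa M\rfloor$. By Markov's inequality, all but at most $c_0N$ of the integers $0\le a<N$ satisfy
\begin{equation}\label{eq:smallinfo}
I(\mathbf w;\Theta_M)\le\gamma M/c_0,\qquad\text{where }\mathbf w=(e_{a+1},\dots,e_{a+M}).
\end{equation}
So we can fix $a$ that satisfies both \eqref{eq:smallinfo} and the conclusion of Lemma \ref{lem:zoom}.

Let $\Sigma$ be the set of unit vectors $(v,1)/|(v,1)|$ with $v\in[-1,1]^n$. The slope $v$ is a bi-Lipschitz function on $\Sigma$, and $2d$ fixed orthogonal images of $\Sigma$ cover the sphere. Hence there are a vertex $i$ and an orthogonal map $O$, from a fixed finite list, such that
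\[
G=G_a\cap\{\be_a\text{ ends at }i\}\cap\{O\theta_a\in\Sigma\}
\]
has probability at least $c_1$. Put $X=\D_k(Ox_a)$. Put $Y=\D_k(v(O\theta_a))$ if $O\theta_a\in\Sigma$, and let $Y$ be one additional symbol otherwise.

The word $\mathbf w$ confines $x_a$ to a set of diameter at most $r_{\max}^M\le2^{-k}$, so $H(X\mid\mathbf w)\le C$. The pair $(\Theta_M,T_{\be_a})$ confines $\theta_a$ to a set of diameter at most $\sqrt d\,2^{-k}$. By Lemma \ref{lem:rot}, it follows that $H(Y\mid\Theta_M)\le C\log N$. As $k$ is comparable to $N$, for large $N$ we have
\[
I(X;Y)+1\le I(\mathbf w;\Theta_M)+H(X\mid\mathbf w)+H(Y\mid\Theta_M)+1\le\frac{3\gamma k}{\kappa c_0}=\frac{c_1\eps k}2 .
\]
Let $p_Q=\PP(X=Q)$ and $w_A=\PP(Y=A)$. On the event $\{X=Q,\ Y=A\}$ put
\[
\iota=\log\frac{\PP(X=Q,\ Y=A)}{p_Qw_A}.
\]
Then $\EE\,\iota=I(X;Y)$ and $\EE\max\{-\iota,0\}\le\EE\,2^{-\iota}\le1$. Hence $\EE\max\{\iota,0\}\le I(X;Y)+1$, and Markov's inequality gives $\PP(\iota>\eps k)\le c_1/2$.

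Restrict $\PP$ to $G\cap\{\iota\le\eps k\}$, and let $m$ be its image under $(Ox_a,v(O\theta_a))$. We check the conditions of Proposition \ref{prop:block} for $K=O(K_i)$, which satisfies the conclusion of Lemma \ref{lem:approx}. By \eqref{eq:stillvis}, $m$ is carried by $W$. Condition (i) holds for large $N$ because $c_1/2\le|m|\le1$. Lemma \ref{lem:zoom} gives
\[
m(D)\le C\Gamma_N2^{-(2n+\tau)l}\qquad(l\ge0,\ D\in\D_l),
\]
and $C\Gamma_N\le2^{\eps k}$ for large $N$, so (ii) holds. Condition (iii) holds because $\iota\le\eps k$ on the event we have kept.

There are only finitely many possibilities for $K$, and $k\to\infty$ as $N\to\infty$. This contradicts Proposition \ref{prop:block}.
\end{proof}

\end{document}
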